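\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Kbar}{{\bar K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\hplus}{h^{+}}
\newcommand{\hhat}{\hat h}

\begin{document}

\title[Heights and degrees of iterates]
{On the heights and degrees of the iterates of a rational self-map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37P15; Secondary: 37P30, 37P55, 11G50}
\keywords{arithmetic degree; dynamical degree; canonical height}

\begin{abstract}
Let $f:X\dashrightarrow X$ be a dominant rational self-map of a projective
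variety over a number field or a one-dimensional function field, and let
$h_X\ge1$ be an ample height. If the dynamical degree $\delta_f$ exceeds~$1$,
we prove that
\[
  h_X\circ f^n\ll \deg(f^n)\,h_X
\]
wherever $f^n$ is defined, with a constant independent of~$n$. For every
such~$f$, the factor $\deg(f^n)$ is best possible. There is a similar bound,
with a necessary extra term, when $\delta_f=1$. Over number fields, if
$\delta_f$ exceeds the second dynamical degree, we show that the bound is
attained along every Zariski dense orbit: $\delta_f^{-n}h_X(f^n(P))$ converges
to a positive limit. This proves the Kawaguchi--Silverman conjecture on dense
orbits for all such maps, in every dimension, without assuming the dynamical
Mordell--Lang conjecture.
\end{abstract}

\maketitle

\section*{Introduction}

Let $f$ be a dominant rational self-map of a projective variety~$X$ of
dimension $N\ge1$. Iteration produces two kinds of sequences, the degrees of
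the maps~$f^n$ and the heights of the points~$f^n(P)$. It is known that the
exponential growth rate of the heights is at most that of the degrees. The
purpose of this article is to compare the sequences themselves.

\begin{definition}
Fix a very ample divisor~$H$ on~$X$. For $0\le j\le N$ put
\[
  \deg_j(f^n)=\bigl((f^n)^*H\bigr)^j\cdot H^{N-j},
  \qquad
  \lambda_j=\lim_{n\to\infty}\deg_j(f^n)^{1/n},
\]
the intersection being computed on the graph of~$f^n$. We write
$\deg(f^n)=\deg_1(f^n)$, and we call $\delta_f=\lambda_1$ the
\emph{dynamical degree} of~$f$.
\end{definition}

The limits exist, are at least~$1$, and form a log-concave
sequence~\cite{Dang,DS,Truong}. A change of~$H$ multiplies $\deg_j(f^n)$ by a
factor bounded away from $0$ and~$\infty$. The following notation is fixed for
the whole article.

\begin{list}{}{\setlength{\labelwidth}{4em}\setlength{\leftmargin}{5em}
\setlength{\labelsep}{1em}}
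\item[$K$] A number field, or the function field of a curve over an
algebraically closed field of any characteristic.
\item[$X,f$] A geometrically integral projective variety over~$K$, with
arbitrary singularities, and a dominant rational self-map over~$K$.
\item[$h_X$] A logarithmic Weil height on $X(\Kbar)$ for some ample divisor. We
put $\hplus_X=\max\{h_X,1\}$.
\item[$I_g$] The complement of the domain of a rational map~$g$.
\item[$X_f(\Kbar)$] The set of points whose forward orbit never meets~$I_f$.
\end{list}

Our main result is the following upper bound.

\begin{theorem}\label{thm:main}
There is a constant $C=C(X,H,h_X,f)$ such that the following hold for every
$n\ge0$ and every $P\in X(\Kbar)\smallsetminus I_{f^n}$, and in particular for
every $P\in X_f(\Kbar)$.
\begin{enumerate}
\item[(a)] If $\delta_f>1$, then
\[
  \hplus_X\bigl(f^n(P)\bigr)\le C\deg(f^n)\,\hplus_X(P).
\]
\item[(b)] With no assumption on~$\delta_f$,
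\[
  \hplus_X\bigl(f^n(P)\bigr)\le C\deg(f^n)\,\hplus_X(P)
  +C\biggl(\sum_{k=0}^n\sqrt{\deg(f^k)}\biggr)^2 .
\]
\end{enumerate}
\end{theorem}

Kawaguchi and Silverman~\cite[Theorem~1]{KS} stated the bound
$\hplus_X\circ f^n\ll_\epsilon(\delta_f+\epsilon)^n\hplus_X$. Their argument
had a gap, and the first complete proof is due to Matsuzawa~\cite{Mat};
see~\cite{XieDML} for singular varieties. The best previous bound is that of Hu
and Song~\cite[Theorem~1.2]{HuSong}. For normal~$X$ they use arithmetic
intersection theory to replace $(\delta_f+\epsilon)^n$ by
\[
  n^{2(s-1)}\delta_f^n\quad\text{if $\delta_f>1$},
  \qquad n^{2N}\quad\text{if $\delta_f=1$},
\]
where $s$ is the largest index with $\lambda_s=\delta_f^s$. Since
Hu~\cite[Theorem~1.1]{Hu} has shown that $\deg(f^n)\ll n^{2(s-1)}\delta_f^n$,
Theorem~\ref{thm:main} contains both of these estimates. They describe the
worst map with given dynamical degrees, whereas Theorem~\ref{thm:main}(a) is
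optimal for each individual map; see Section~\ref{sec:remarks}. Our proof is
independent of~\cite{Hu,HuSong}. Its main arithmetic tool is Siegel's lemma.

On projective space we also obtain the best leading constant.

\begin{corollary}\label{cor:PN}
Let $f:\PP^N\dashrightarrow\PP^N$ be dominant with $\delta_f>1$, let $H$ be a
hyperplane, and let $h$ be the standard height. There is a constant~$C$ such
that
\[
  h\bigl(f^n(P)\bigr)\le\deg(f^n)\bigl(h(P)+C\bigr)
  \quad\text{for all $n\ge0$ and all $P\notin I_{f^n}$.}
\]
\end{corollary}

Silverman~\cite[Question~18]{Sil} asked whether the canonical height
$\limsup h(f^n(P))/n^\ell\delta_f^n$ is finite when $\delta_f>1$, where
$n^\ell\delta_f^n$ is the conjectural order of growth of $\deg(f^n)$.
Corollary~\ref{cor:PN} gives a positive answer whenever
$\deg(f^n)\ll n^\ell\delta_f^n$.

We turn to the question of whether the upper bound is attained along a single
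orbit.

\begin{definition}
For $P\in X_f(\Kbar)$, the \emph{arithmetic degree} $\alpha_f(P)$ is the limit
of $\hplus_X(f^n(P))^{1/n}$, if there is one, and $\overline\alpha_f(P)$ is the
limit superior. The orbit of~$P$ is \emph{generic} if, for each proper closed
subset $Z\subset X$, there are only finitely many~$n$ with $f^n(P)\in Z$.
\end{definition}

\begin{conjecture}[{Kawaguchi--Silverman \cite[Conjecture~6(d)]{KS}}]
\label{conj:KS}
If $K$ is a number field and $P\in X_f(\Kbar)$ has Zariski dense orbit, then
$\alpha_f(P)$ exists and equals~$\delta_f$.
\end{conjecture}

We prove this for the maps with $\lambda_1>\lambda_2$, which are called
\emph{$1$-cohomologically hyperbolic}.

\begin{theorem}\label{thm:KSC}
Let $K$ be a number field, let $N\ge2$, and assume that $\delta_f>\lambda_2$.
Let $P\in X_f(\Kbar)$.
\begin{enumerate}
\item[(a)] If the orbit of~$P$ is Zariski dense, then it is generic and
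$\alpha_f(P)=\delta_f$.
\item[(b)] Otherwise $\overline\alpha_f(P)\le\lambda_2$.
\end{enumerate}
\end{theorem}

For these maps, Matsuzawa and Wang~\cite{MW} proved that
$\alpha_f(P)=\delta_f$ on the assumption that the orbit is generic. That dense
orbits are generic is a prediction of the dynamical Mordell--Lang conjecture.
Xie~\cite{Xie} removed the assumption for surfaces. Theorem~\ref{thm:KSC}(a)
removes it in every dimension, and proves the prediction as well.

For the same maps we can pass from the growth rate to an asymptotic formula.

\begin{theorem}\label{thm:canht}
Let $K$ be a number field, let $N\ge2$, and assume that $\delta_f>\lambda_2$.
There are a number $\eta<\delta_f$ and a function $\hhat_f$ on $X_f(\Kbar)$
with the following properties.
\begin{enumerate}
\item[(a)] $h_X\bigl(f^n(P)\bigr)=\hhat_f(P)\,\delta_f^n+O_P(\eta^n)$.
\item[(b)] $\hhat_f\circ f=\delta_f\hhat_f$ and $0\le\hhat_f\ll\hplus_X$.
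\item[(c)] $\hhat_f(P)>0$ if and only if the orbit of~$P$ is Zariski dense. In
that case $\hplus_X\bigl(f^n(P)\bigr)\asymp\deg(f^n)$.
\end{enumerate}
\end{theorem}

Positivity of the canonical height on dense orbits was conjectured for maps
of~$\PP^N$ in~\cite{Sil}. On surfaces, canonical heights of this kind were
constructed for automorphisms~\cite{Kaw}, for polynomial maps of small
topological degree~\cite{JW}, and for birational maps~\cite{JR}.
Theorem~\ref{thm:canht} requires neither algebraic stability nor an
eigendivisor. We do not prove Conjecture~\ref{conj:KS} when
$\lambda_2\ge\delta_f>1$.

Sections~\ref{sec:basic}--\ref{sec:interp} prepare for the proof of
Theorem~\ref{thm:main}, which is given in Section~\ref{sec:main}.
Theorems~\ref{thm:KSC} and~\ref{thm:canht} are proved in
Sections~\ref{sec:KSC} and~\ref{sec:canht}.

\section{Some remarks on sharpness}\label{sec:remarks}

\begin{remark}
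For no map~$f$ can the factor $\deg(f^n)$ in Theorem~\ref{thm:main} be
replaced by one of smaller order, even along a subsequence. Fix~$n$, and let
$\Gamma$ be the intersection of $N-1$ general members of~$|H|$. On the strict
transform of~$\Gamma$ in the graph of~$f^n$, the divisors $(f^n)^*H$ and~$H$
have degrees $\deg(f^n)$ and~$H^N$. Hence
\[
  \lim_{P\in\Gamma(\Kbar),\ h_H(P)\to\infty}
  \frac{h_H\bigl(f^n(P)\bigr)}{h_H(P)}=\frac{\deg(f^n)}{H^N}.
\]
Over a number field these points may be taken in $X_f(\Kbar)$. Indeed,
by~\cite{Amerik} there are a $p$-adic field $L\supset K$ and a nonempty
$p$-adic open set of smooth points of $X(L)$ whose orbits avoid~$I_f$. We may
choose $\Gamma$ to have a smooth $L$-point in this set, and then $\Gamma$ has
algebraic points of unbounded height in it.
\end{remark}

\begin{remark}
Part~(a) fails for $\delta_f=1$, and the last term in~(b) cannot be lowered in
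general. Let $a$ be a point of positive canonical height on an elliptic
curve~$E$, and define $f:E^N\to E^N$ by
\[
  f(z_1,\dots,z_N)=(z_1+a,\;z_2+z_1,\;\dots,\;z_N+z_{N-1}).
\]
Then $\deg(f^n)\asymp n^{2N-2}$, so the last term in~(b) has order~$n^{2N}$.
So does the height of $f^n(0)$, whose last coordinate is $\binom nNa$.
\end{remark}

\begin{remark}
The map $(x,y)\mapsto(x^2+1,xy^2+1)$ of~$\PP^2$ has
$\deg(f^n)=(n+2)2^{n-1}$ and $\lambda_2=4$. Here Theorem~\ref{thm:main} gives
the factor $n2^n$, while \cite[Theorem~1.2]{HuSong} gives $n^22^n$. If
$\delta_f=1$ and $\deg(f^n)\ll n^\ell$, then we get
$n^\ell\hplus_X(P)+n^{\ell+2}$ in place of $n^{2N}\hplus_X(P)$.
\end{remark}

\section{Basic estimates for heights}\label{sec:basic}

In this section we choose coordinates, recall some standard estimates, and
prove a lemma on specializing polynomial relations.

Embed $X$ in $\PP^r$, with $r>N$, so that $H$ is a hyperplane section, and let
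$h$ be the standard height. Any two ample heights $\hplus_X$ are comparable, so
we may take $h_X=h$ in Theorems~\ref{thm:main} and~\ref{thm:KSC}. The same
holds in Theorem~\ref{thm:canht} if we take for~$H$ a multiple of the divisor
defining~$h_X$. We abbreviate
\[
  \delta=\delta_f,\qquad d_n=\deg(f^n),\qquad
  s_n=\Bigl(\sum_{k=0}^n\sqrt{d_k}\Bigr)^2 .
\]
Unless we say otherwise, $C$ denotes a large constant that depends only on
$K$, on $X\subset\PP^r$ and on~$f$, and that may change from line to line.

After enlarging~$K$ and making a general linear change of coordinates,
\[
  \pi=[x_0,\dots,x_N]:X\longrightarrow\PP^N
\]
is a finite morphism, and $[x_0,\dots,x_{N+1}]$ maps $X$ birationally onto a
hypersurface $G=0$, where $G$ is monic in~$x_{N+1}$, say of degree~$e$. (For
$X=\PP^N$ we take $G=x_{N+1}$.) Put
\[
  S=\Kbar[x_0,\dots,x_N],\qquad R=S[x_{N+1}]/(G).
\]
The graded domain~$R$ is free over~$S$. We identify $R_t$ with the space of
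forms of degree~$t$ that have degree less than~$e$ in~$x_{N+1}$. We also fix
forms $f_0,\dots,f_r$ in $x_0,\dots,x_{N+1}$ such that $f=[f_0,\dots,f_r]$ on a
dense open subset of~$X$.

The height of a polynomial, of a tuple of polynomials, or of a linear equation
is the projective height of its vector of coefficients. In the first two of
the following facts, $C$ depends only on the number of variables and of
polynomials. See~\cite[Sections~1.6, 2.8, 2.9]{BG}
and~\cite[Sections~B.2, B.7]{HS}.

\begin{enumerate}
\item[(H1)] If $u$ is a tuple of multihomogeneous forms of multidegree
$(t_i)$, not all zero at $(Q_i)$, then
$h(u(Q_1,Q_2,\dots))\le h(u)+\sum t_i\bigl(h(Q_i)+C\bigr)$.
\item[(H2)] (Gauss, Gelfond) If $w$ is a nonzero polynomial and $u$ is a
nonzero tuple of polynomials, then $|h(wu)-h(w)-h(u)|\le C\deg(wu)$.
\item[(H3)] (Cramer) If a system of homogeneous linear equations over~$\Kbar$
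in $M$ unknowns, each of height at most~$\Lambda$, has a nonzero solution, then
it has one of height at most $M(\Lambda+\log M)$.
\item[(H4)] (Siegel) If in addition the solution space has dimension~$w$ and is
defined over~$K$, then there is a nonzero solution of height at most
\[
  \frac{M-w}{w}(\Lambda+\log M)+c_K,
\]
where $c_K$ depends only on~$K$.
\end{enumerate}

The equations in (H4) need not be defined over~$K$. Indeed, Hadamard's
inequality bounds the absolute height of the solution space by
$(M-w)(\Lambda+\log M)$. One then applies the Bombieri--Vaaler
theorem~\cite[Theorem~2.9.4]{BG} over~$K$ or, for a function field, the
Riemann--Roch theorem to the corresponding subbundle of the trivial bundle.

The next lemma is the reason that our bounds have no exceptional set.

\begin{lemma}\label{lem:root}
Let $V$ be an irreducible variety over~$\Kbar$, let $p:V\to\PP^k$ be finite and
surjective with $k\ge1$, and let $\psi$ be a rational function on~$V$ that is
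regular at a point~$Q$. Suppose that $F(p,\psi)=0$, where $F(z,Y)\ne0$ is
homogeneous of degree~$t$ in $z=(z_0,\dots,z_k)$. Then
\[
  h\bigl(\psi(Q)\bigr)\le t\,h\bigl(p(Q)\bigr)+h(F)+C\deg F,
\]
where $\deg F$ is the total degree and $C$ depends only on~$k$.
\end{lemma}

\begin{proof}
Dehomogenize in a standard affine chart containing $a=p(Q)$, and write
$F(a+z,Y)=\sum_\iota F_\iota(Y)z^\iota$. By the triangle inequality, every
nonzero~$F_\iota$ has height at most $h(F)+t\,h(a)+Ct$. By (H2), it suffices to
show that $\psi(Q)$ is a root of one of them.

Let $j$ be the least value of $|\iota|$ with $F_\iota\ne0$, and let
$v\in\Kbar^k$ be nonzero. The preimage of the line $\{a+\tau v\}$ is defined
near~$Q$ by $k-1$ equations, so it contains an irreducible curve through~$Q$.
On this curve the function~$\tau$ vanishes at~$Q$, but not identically, since
$p$ is finite. Dividing $F(a+\tau v,\psi)=0$ by~$\tau^j$ and evaluating at~$Q$
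gives
\[
  \sum_{|\iota|=j}F_\iota\bigl(\psi(Q)\bigr)v^\iota=0 .
\]
As $v$ is arbitrary, $F_\iota(\psi(Q))=0$ whenever $|\iota|=j$.
\end{proof}

\section{A divisor inequality for iterates}\label{sec:divisor}

Our aim here is to show that $s_n\ll d_n$ when $\delta>1$. We write $H_n$ for
the pullback of~$H$ by~$f^n$ to a normal projective birational model of~$X$ on
which all the maps under discussion are morphisms. These divisors are nef and
big. Raising all indices by~$m$ amounts to pulling back by~$f^m$, so it
preserves bigness of linear combinations, and it multiplies intersection
numbers by the topological degree~$\lambda_N^m$. In particular, since
$CH_0-H_1$ is big,
\begin{equation}\label{eq:onestep}
  d_{n+1}\le Cd_n,\qquad
  H_0^{N-2}\cdot H_n\cdot H_{n+1}\le C\deg_2(f^n)\quad\text{if $N\ge2$.}
\end{equation}

Put $\mu_j=\lambda_j/\lambda_{j-1}$ and $\mu_{N+1}=0$, so that
$\delta=\mu_1\ge\dots\ge\mu_N>\mu_{N+1}$. The following is a form of Xie's
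recursive inequality~\cite{Xie}. We include a proof of the version we need.

\begin{proposition}\label{prop:big}
Let $1\le s\le N$, and let $a,b$ be rational numbers with
$\mu_{s+1}<b\le a<\mu_s$. Then $a^{-m}H_{2m}+b^mH_0-3H_m$ is big for all
large~$m$.
\end{proposition}

\begin{proof}
We use two facts about nef divisors, valid in any characteristic. Siu's
criterion~\cite[Theorem~2.2.15]{Laz} says that $M-A$ is big if
$M^N>N\,M^{N-1}\cdot A$. The reverse Khovanskii--Teissier
inequality~\cite[Theorem~3.5]{JL} says that
\[
  (A^N)(D_1\cdots D_N)\le
  \binom Nj(D_1\cdots D_j\cdot A^{N-j})(A^j\cdot D_{j+1}\cdots D_N).
\]
Taking $A=H_m$ and $D_1=\dots=D_j=H_{2m}$, and cancelling $\lambda_N^m$, we get
\[
  H_{2m}^j\cdot H_m\cdot H_0^{N-1-j}\le C\deg_j(f^m)\deg_{j+1}(f^m)
  \qquad(0\le j<N).
\]
So $M=a^{-m}H_{2m}+b^mH_0$ satisfies
\begin{align*}
  \limsup_{m\to\infty}\,(M^{N-1}\cdot H_m)^{1/m}&\le\max_{0\le j<N}\omega_j,
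  &\omega_j&=a^{-j}b^{N-1-j}\lambda_j\lambda_{j+1},\\
  \liminf_{m\to\infty}\,(M^N)^{1/m}&\ge\omega,
  &\omega&=a^{-s}b^{N-s}\lambda_s^2 .
\end{align*}
The ratio $\omega_j/\omega_{j-1}=\mu_j\mu_{j+1}/ab$ is greater than~$1$ for
$j<s$ and less than~$1$ for $j>s$. Hence the largest~$\omega_j$ is
$\omega_{s-1}=(a/\mu_s)\omega$ or, if $s<N$, possibly
$\omega_s=(\mu_{s+1}/b)\omega$. Both are less than~$\omega$, so Siu's criterion
applies to $M-3H_m$ for large~$m$.
\end{proof}

\begin{corollary}\label{cor:sum}
If $\delta>1$, then $s_n\le Cd_n$ for all $n\ge0$.
\end{corollary}

\begin{proof}
Let $s$ be the largest index with $\mu_s=\delta$. Choose a rational number
$a=b$ strictly between $\max\{1,\mu_{s+1}\}$ and~$\delta$, and fix~$m$ as in
Proposition~\ref{prop:big}. Raising the indices by~$n$ and intersecting with
$H_0^{N-1}$ shows that $e_n=a^{-n}d_n$ satisfies
\[
  e_{n+2m}+e_n\ge3e_{n+m}.
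\]
Along each residue class modulo~$m$, the sequence $e_n$ is therefore convex. It
tends to infinity, so $e_{n+m}\ge e_n$ for all large~$n$. For large $k\le n$,
choose $k'\equiv k\pmod m$ with $n\le k'<n+m$. Then $e_k\le e_{k'}\le Ce_n$
by~\eqref{eq:onestep}. After increasing~$C$, we have $d_k\le Ca^{k-n}d_n$ for
all $k\le n$, and it remains to sum a geometric series.
\end{proof}

\section{A height inequality for rational functions}\label{sec:interp}

In this section we bound all the values of a rational function in terms of its
degree and of its values on a fixed dense set of small points.

\begin{definition}
A \emph{presentation of degree $t\ge1$} of $\psi\in\Kbar(X)$ is a pair
$u=(u_0,u_1)$ of forms of degree~$t$ in $x_0,\dots,x_{N+1}$ with $G\nmid u_0$
and $\psi=u_1/u_0$. It is \emph{reduced} if $u\in R_t^2$.
\end{definition}

\begin{lemma}\label{lem:degree}
Let $\varphi=x_i/x_j$, where $0\le i,j\le r$ and $x_j$ is not identically zero
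on~$X$. Then $\varphi\circ f^n$ has a presentation of degree at most~$Cd_n$.
\end{lemma}

\begin{proof}
Let $X'$ be the normalization of~$X_\Kbar$. The ring
$R'=\bigoplus_{t\ge0}H^0(X',tH)$ is a finite $R$-module with the same fraction
field as~$R$, so $gR'\subset R$ for some nonzero homogeneous $g\in R$. The
polar divisor~$D$ of $\psi=\varphi\circ f^n$ on~$X'$ is bounded by the pullback
under~$f^n$ of the hyperplane $x_j=0$, so $D\cdot H^{N-1}\le d_n$. Thus
$\pi_*D$ is the divisor of a form $w\in S$ of degree at most~$d_n$. Since
$\pi^*\pi_*D\ge D$, we have $w\psi\in R'$, and $(gw,gw\psi)$ is the required
presentation.
\end{proof}

\begin{lemma}\label{lem:everywhere}
If $\psi$ has a reduced presentation~$u$ of degree~$t$, then
\[
  h\bigl(\psi(P)\bigr)\le e\,h(u)+Ct\,\hplus(P)
\]
at every point~$P$ where $\psi$ is regular, even if $u_0(P)=0$.
\end{lemma}

\begin{proof}
Let $F(x,Y)$ be the determinant of multiplication by $Yu_0-u_1$ on the free
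$S[Y]$-module $R[Y]$. It is the characteristic polynomial of~$\psi$ times the
norm of~$u_0$, so $F\ne0$ and $F(\pi,\psi)=0$. It is homogeneous of degree~$et$
in~$x$. It is also a fixed form of degree~$e$, with coefficients in~$S$,
evaluated at the $e$~coordinates of $Yu_0-u_1$. Hence $h(F)\le e\,h(u)+Ct$, and
Lemma~\ref{lem:root} applies.
\end{proof}

Let $\Sigma$ be the set of $Q\in X(\Kbar)$ such that $\pi(Q)$ can be written
with coordinates that are roots of unity. This set is Zariski dense. It has
bounded height, since $h=h\circ\pi+O(1)$ on~$X$. The important feature of the
next estimate is that the coefficient of~$B$ tends to~$1$ as $t/d\to\infty$.

\begin{proposition}\label{prop:interp}
There are constants $C_0$ and $C$ with the following property. Suppose that
$\psi\in K(X)$ has a presentation of degree~$d$, and that $h(\psi(Q))\le B$ for
a Zariski dense set of points $Q\in\Sigma$. Then for every integer $t\ge C_0d$,
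the function~$\psi$ has a reduced presentation~$u$ of degree~$t$ with
\[
  h(u)\le B+C\Bigl(t+\frac{dB}{t}\Bigr).
\]
\end{proposition}

\begin{proof}
The space $W=\{(u_0,u_1)\in R_t^2:u_1=\psi u_0\}$ is defined over~$K$, and its
nonzero elements are presentations of~$\psi$. Multiplying the given
presentation by $R_{t-d}$ shows that $w=\dim W\ge\dim R_{t-d}$. The number of
unknowns is $M=2\dim R_t$. For $t\ge e$, the dimension of~$R_t$ is a fixed
polynomial in~$t$, so if $C_0$ is large, then
\[
  \frac{M-w}{w}\le1+\frac{Cd}{t}.
\]
By density, $W$ is defined by the equations $u_1(Q)-\psi(Q)u_0(Q)=0$, with $Q$
in the given set. Each has height at most $h(\psi(Q))+t\,h(Q)\le B+Ct$. Also
$\log M\le Ct$. So (H4) gives a nonzero $u\in W$ with
$h(u)\le(1+Cd/t)(B+Ct)+c_K$.
\end{proof}

\section{The upper bound for the height of an iterate}\label{sec:main}

We now combine the preceding results. The idea is to follow the heights of the
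values of~$f^n$ on~$\Sigma$, and to choose a new presentation after each step.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:sum}, it suffices to prove~(b). Let $\varphi=x_i/x_j$ be
as in Lemma~\ref{lem:degree}, and put $\psi_n=\varphi\circ f^n$. Let $B_0$ be
an upper bound for~$h$ on~$\Sigma$, and define~$B_n$ by
\[
  \sqrt{B_{n+1}}=\sqrt{B_n}+C_1\sqrt{d_n},
\]
where $C_1$ will be chosen below. We claim that
\begin{equation}\label{eq:Bn}
  h\bigl(\psi_n(Q)\bigr)\le B_n
\end{equation}
for all $Q\in\Sigma$ outside a proper closed subset, which may depend on~$n$.

This is clear for $n=0$. Assume it for~$n$. By Lemma~\ref{lem:degree},
$\psi_n$ has a presentation of degree $d\le Cd_n$. Apply
Proposition~\ref{prop:interp} with $t=\lceil C_0d+\sqrt{dB_n}\,\rceil$. We
obtain a presentation~$u$ of degree~$t$ with
\[
  t\le C\bigl(d_n+\sqrt{d_nB_n}\bigr),\qquad h(u)\le B_n+Ct .
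\]
For $Q\in\Sigma$ outside a proper closed subset, the $f_k(Q)$ are not all zero
and $u_0(f(Q))\ne0$, because $f$ is dominant. For such~$Q$, (H1) gives
$h(f(Q))\le C$ and then
\[
  h\bigl(\psi_{n+1}(Q)\bigr)=h\bigl(u(f(Q))\bigr)\le h(u)+Ct
  \le B_n+C\bigl(d_n+\sqrt{d_nB_n}\bigr).
\]
The last constant depends on neither $n$ nor~$C_1$. So the right side is at
most $B_{n+1}$ if $C_1$ was chosen large enough. This proves~\eqref{eq:Bn}.

We have $B_n\le Cs_n$ and $d_n\le s_n$. A second application of
Proposition~\ref{prop:interp}, now with $t=\lceil C_0d\rceil$, gives a reduced
presentation~$u$ of~$\psi_n$ with
\begin{equation}\label{eq:pres}
  \deg u\le Cd_n,\qquad h(u)\le Cs_n .
\end{equation}
By Lemma~\ref{lem:everywhere}, $h(\psi_n(P))\le Cd_n\hplus(P)+Cs_n$ wherever
$\psi_n$ is regular.

Finally, let $P\notin I_{f^n}$, and choose~$j$ with $x_j(f^n(P))\ne0$. All of
the functions $(x_i/x_j)\circ f^n$ are regular at~$P$, and $h(f^n(P))$ is at
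most the sum of the heights of their values there. This gives~(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:PN}]
Here $R=S$. Take presentations of the $N$ functions $(x_i/x_0)\circ f^n$
satisfying~\eqref{eq:pres}, and put them over the product of their
denominators. The result is a tuple of forms that defines~$f^n$, of degree at
most~$Cd_n$ and height at most $Cs_n\le Cd_n$. It is a polynomial multiple of
the tuple~$F_n$ of coprime forms of degree~$d_n$ that defines~$f^n$. Thus
$h(F_n)\le Cd_n$ by (H2), and (H1) completes the proof.
\end{proof}

\section{An application to arithmetic degrees}\label{sec:KSC}

From now on $N\ge2$. We shall show that along a stretch of an orbit that ends
on a given hypersurface, the growth of the height is limited by~$\lambda_2$
rather than by~$\lambda_1$. For use in Section~\ref{sec:canht}, we keep rough
track of the dependence on the hypersurface.

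\begin{definition}
Let $T\ge2$. A function $\psi\in\Kbar(X)$ has \emph{size at most~$T$} if it has
a presentation whose degree and height are both at most~$T$.
\end{definition}

Substituting the~$f_k$ into a presentation shows that $\psi\circ f$ then has
size at most~$CT$. Similarly, a quotient of two linear forms in
$x_0,\dots,x_r$ whose nonzero coefficients are roots of unity has size at
most~$C$.

For $c=[1,c_1,\dots,c_N]\in\PP^N$ with the~$c_i$ roots of unity, let
\[
  \xi=[x_1-c_1x_0,\dots,x_N-c_Nx_0]:X\dashrightarrow\PP^{N-1}
\]
be the composition of~$\pi$ with the projection from~$c$. Given rational
functions $\psi$ and~$\psi'$, we denote by $\Xi,\Psi,\Psi'$ the pullbacks of
the hyperplane classes by $\xi,\psi,\psi'$ to a suitable normal model of~$X$.
These classes are nef, and $H_0-\Xi$ is effective.

\begin{lemma}\label{lem:relation}
Let $\psi,\psi'$ have size at most~$T$, and suppose that $\psi'$ is
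transcendental over $\xi^*\Kbar(\PP^{N-1})$. Then the closure of the image of
$(\xi,\psi,\psi')$ in $\PP^{N-1}\times\PP^1\times\PP^1$ is a hypersurface. Its
irreducible equation $F(z,Y,Y')$ has degree and height at most~$T^C$. The
degrees $t_0,t_1,t_2$ of~$F$ in $z,Y,Y'$ satisfy
\begin{equation}\label{eq:tridegree}
  \kappa t_0=\Xi^{N-2}\cdot\Psi\cdot\Psi',\qquad
  \kappa t_1=\Xi^{N-1}\cdot\Psi',\qquad
  \kappa t_2=\Xi^{N-1}\cdot\Psi,
\end{equation}
where $\kappa\ge1$ is the degree of~$X$ over the hypersurface.
\end{lemma}

\begin{proof}
The image has dimension~$N$, and \eqref{eq:tridegree} is the projection
formula. Let $u,u'$ be presentations of degree and height at most~$T$, each
scaled to have a coefficient equal to~$1$. The space of forms~$F_1$ of
tridegree $(D,D,D)$ has dimension at least $D^{N+1}/(N-1)!$. Substituting
$(\xi,u,u')$ maps it to a graded piece of~$R$ of dimension at most $C(DT)^N$.
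So for some $D\le CT^N$ there is a polynomial identity
\[
  F_1(\xi,u,u')=AG\qquad\text{with $F_1\ne0$.}
\]
Regard it as a linear system for the coefficients of $F_1$ and~$A$. There are
at most~$T^C$ unknowns, the equations have height at most~$T^C$, and $F_1\ne0$
in every nonzero solution. By (H3) we may take $h(F_1)\le T^C$. Since $F$
divides the dehomogenization of~$F_1$, the result follows from (H2).
\end{proof}

\begin{proposition}\label{prop:return}
Let $Q\in X_f(\Kbar)$ and $l\ge1$. Suppose that a nonzero function~$\beta$ of
size at most~$T$ is regular at $f^l(Q)$ and vanishes there. Then
\[
  h\bigl(f^l(Q)\bigr)\le CT\deg_2(f^l)\,\hplus(Q)+T^CC^l .
\]
\end{proposition}

\begin{proof}
As in Section~\ref{sec:main}, it suffices to bound $h(\psi(Q))$ for
$\psi=(x_i/x_j)\circ f^l$, where $x_j(f^l(Q))\ne0$. Put
$\psi'=\beta\circ f^l$. Both functions are regular at~$Q$ and have size at most
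$TC^l$. Since $\psi'\ne0$ and $\psi'(Q)=0$, there is an irreducible closed
subvariety $V\ni Q$ of dimension $N-1$ on which $\psi'$ vanishes. Choose the
center~$c$ outside $\pi(V)$. Then $\xi|_V:V\to\PP^{N-1}$ is a finite surjective
morphism.

The function~$\psi'$ is transcendental over $\xi^*\Kbar(\PP^{N-1})$. For if
$F_0(\xi,\psi')=0$ with $F_0$ irreducible, then restriction to~$V$ gives
$F_0(z,0)=0$. So $F_0$ is a constant times~$Y'$, contrary to $\psi'\ne0$.

Let $F$ be the polynomial of Lemma~\ref{lem:relation}. Its degree and height
are at most $T^CC^l$. The classes $H_0-\Xi$, $H_l-\Psi$ and $TH_l-\Psi'$ are
effective, and all six classes involved are nef. So \eqref{eq:tridegree} gives
\[
  t_0\le\Xi^{N-2}\cdot\Psi\cdot\Psi'\le T\,H_0^{N-2}\cdot H_l^2=T\deg_2(f^l).
\]
As $F$ is irreducible and $\psi'\ne0$, the polynomial $F(z,Y,0)$ is nonzero.
We have $F(\xi,\psi,0)=0$ on~$V$. Now apply Lemma~\ref{lem:root} to $\xi|_V$
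and $\psi|_V$, noting that $h(\xi(Q))\le h(Q)+C$.
\end{proof}

Let $Z\subset X$ be a proper closed subset, and let $g\in S$ be a nonzero form
vanishing on $\pi(Z)$. Taking $\beta=g/x_j^{\deg g}$ for a suitable $j\le N$,
we find a constant $C_Z\ge2$, independent of $l\ge1$ and $Q\in X_f(\Kbar)$,
such that
\begin{equation}\label{eq:return}
  f^l(Q)\in Z\quad\Longrightarrow\quad
  \hplus\bigl(f^l(Q)\bigr)\le C_Z\deg_2(f^l)\,\hplus(Q)+C_Z^l .
\end{equation}
This is a pointwise counterpart of the fact, exploited in~\cite{MW}, that
$\lambda_2$ controls the dynamics on invariant hypersurfaces.

We also need the weak dynamical Mordell--Lang
theorem~\cite[Theorem~1.4 and Corollary~1.5]{BGT}. It says that for
$P\in X_f(\Kbar)$ and $Z$ closed, the set $\{n:f^n(P)\in Z\}$ is the union of
finitely many arithmetic progressions and a set of density zero. If the orbit
is dense and $Z\ne X$, then no infinite progression occurs. Otherwise a tail of
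the orbit would lie in the union of~$Z$ and finitely many of its images.

In the following proof, the passage from a big divisor to a recursion for
heights comes from~\cite{MW,Xie}, and the use of sets of density zero comes
from~\cite{Xie}. The new ingredient is~\eqref{eq:return}.

\begin{proof}[Proof of Theorem~\ref{thm:KSC}]
Write $P_n=f^n(P)$ and $h_n=\hplus(P_n)$. Theorem~\ref{thm:main}, applied with
$n=1$, gives $h_{n+1}\le Ch_n$.

(a) The points~$P_n$ are distinct and are defined over one number field, so
$h_n\to\infty$ by Northcott's theorem. Since $\mu_2=\lambda_2/\delta<1$, we can
choose rational numbers $a,b$ with
\[
  \mu_2<b<1\le\lambda_2<a<\delta .
\]
Fix~$m$ as in Proposition~\ref{prop:big} with $s=1$. A height attached to a big
divisor is bounded below on a dense open set. So there is a proper closed
subset $Z\subset X$ such that the numbers $g_k=h_{km}$ satisfy, for large~$k$,
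\begin{equation}\label{eq:recursion}
  P_{(k-1)m}\notin Z\quad\Longrightarrow\quad
  a^{-m}g_{k+1}+b^mg_{k-1}\ge3g_k-O(1)\ge2g_k .
\end{equation}
We are free to enlarge~$Z$. As $\lambda_2<a$, there is an integer $J\ge1$ with
$C_Z\deg_2(f^{Jm})\le\frac12a^{Jm}$. Then \eqref{eq:return} gives, for
large~$k$,
\begin{equation}\label{eq:slow}
  P_{km}\in Z\quad\Longrightarrow\quad g_k<a^{Jm}g_{k-J}.
\end{equation}

Call $k$ \emph{fast} if $g_k\ge a^mg_{k-1}$, and \emph{falling} if
$g_k\le b^mg_{k-1}$. No index is both. For large~$k$, the implications
\eqref{eq:recursion} and~\eqref{eq:slow} give two rules.
\begin{enumerate}
\item[(i)] If $k$ is not falling and $P_{(k-1)m}\notin Z$, then $k+1$ is fast.
\item[(ii)] If $k-J+1,\dots,k$ are all fast, then $P_{km}\notin Z$.
\end{enumerate}

We claim that runs of $J+1$ consecutive fast indices occur arbitrarily far out.
Suppose not, and let $k$ be large and not falling. Then one of the points
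$P_{(k-1)m},P_{km},\dots,P_{(k+J-1)m}$ lies in~$Z$, since otherwise (i) would
make $k+1,\dots,k+J+1$ fast. So the indices that are not falling have density
zero. Since $g_k\le C^mg_{k-1}$ for all~$k$, we get $g_k\le b^{mk}e^{o(k)}$.
This contradicts $g_k\ge1$ and proves the claim.

Now suppose that $k-J,\dots,k$ are fast and that $k$ is large. Then
$P_{(k-1)m}\notin Z$ by~(ii), and so $k+1$ is fast by~(i). By induction, all
large~$k$ are fast and satisfy $P_{km}\notin Z$.

It follows that $g_k\gg a^{km}$. Together with $h_{n+1}\le Ch_n$, this gives
$\liminf h_n^{1/n}\ge a$. Letting $a\to\delta$ and using
Theorem~\ref{thm:main}, we get $\alpha_f(P)=\delta$. To see that the orbit is
generic, fix $a,b,m$, enlarge~$Z$ to contain a given proper closed subset, and
apply the argument to each of $P_0,\dots,P_{m-1}$.

(b) Let $Z$ be the closure of the orbit. By~\eqref{eq:return},
$h_{n+l}\le C_Z\deg_2(f^l)h_n+C_Z^l$ for all $n$ and~$l$. Iterating with $l$
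fixed gives $\overline\alpha_f(P)^l\le C_Z\deg_2(f^l)$. Now let $l\to\infty$.
\end{proof}

\section{Convergence and positivity of canonical heights}\label{sec:canht}

To prove Theorem~\ref{thm:canht}, we show that the ratios of consecutive
heights along a dense orbit converge exponentially fast. The first of two
lemmas replaces the height of a point by the height of a single number.

\begin{lemma}\label{lem:pencil}
Let $L$ be a number field. There is a constant $C_L=C(L,r)$ such that for each
$y\in\PP^r(L)$, the inequality
\[
  \Bigl|h\Bigl(\frac{\zeta_0y_0+\dots+\zeta_ry_r}
  {\zeta_0'y_0+\dots+\zeta_r'y_r}\Bigr)-h(y)\Bigr|\le C_L\sqrt{\hplus(y)}
\]
holds for all tuples $(\zeta,\zeta')$ of roots of unity outside a proper closed
subset of $\PP^{2r+1}$, which may depend on~$y$.
\end{lemma}

\begin{proof}
View the quotient as a function~$\psi$ on $\PP^{2r+1}$. Its values at roots of
unity have height at most $h(y)+C$ by (H1). Suppose that they have height at
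most~$B$ on a dense set. Apply Proposition~\ref{prop:interp} to $\PP^{2r+1}$
over~$L$, with $d=1$ and $t=\lceil C_0+\sqrt B\,\rceil$. This gives a
presentation~$u$ with $h(u)\le B+O(t)$. It is a polynomial multiple of the
pair of coprime linear forms defining~$\psi$, and this pair has height~$h(y)$.
So (H2) gives $h(y)\le B+O(1+\sqrt B)$. If $C_L$ is large, this is impossible
for $B=h(y)-C_L\sqrt{\hplus(y)}\ge0$.
\end{proof}

The second lemma compares the heights of two functions. Its auxiliary
polynomial is of the kind that Habegger~\cite{Hab} uses to compare the heights
of the coordinates on a plane curve.

\begin{lemma}\label{lem:compare}
Let $\psi,\psi'$ have size at most~$T$, let $q$ be an integer with
$2\le q\le T$, and suppose that $d=\Xi^{N-1}\cdot\Psi$ and
$d'=\Xi^{N-1}\cdot\Psi'$ are positive. Let $\Omega\subset X$ be the open set
where $x_0\ne0$, $\pi\ne c$, and $\psi,\psi'$ are regular. There is a nonzero
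function~$\beta$ of size at most~$T^C$, regular on~$\Omega$, such that
\[
  (q-1)\,d'\,h\bigl(\psi(Q)\bigr)\le(q+1)\,d\,h\bigl(\psi'(Q)\bigr)
  +Nq^2(\Xi^{N-2}\cdot\Psi\cdot\Psi')\,h(Q)+T^C
\]
for all $Q\in\Omega(\Kbar)$ with $\beta(Q)\ne0$.
\end{lemma}

\begin{proof}
Since $d'>0$, Lemma~\ref{lem:relation} applies. We use its notation, and note
that $t_1,t_2\ge1$. Put $t=Nq^2t_0$ and $\nu(t)=\binom{t+N-1}{N-1}$. We look
for a polynomial $U(z,Y,Y')\ne0$, homogeneous of degree $t-t_0$ in~$z$, with
$\deg_YU<qt_1$ and $\deg_{Y'}U<qt_2$, such that the coefficient of~$Y^j$
in~$UF$ vanishes for $t_1\le j<qt_1$. This is a linear system with
\[
  \nu(t-t_0)\,q^2t_1t_2\ \text{ unknowns}
  \quad\text{and}\quad
  \nu(t)\,(q^2-1)t_1t_2\ \text{ equations.}
\]
There are more unknowns than equations, because
\[
  \frac{\nu(t-t_0)}{\nu(t)}=\prod_{i=1}^{N-1}\Bigl(1-\frac{t_0}{t+i}\Bigr)
  \ge1-\frac{(N-1)t_0}{t+1}>1-\frac1{q^2}.
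\]
By (H3) and (H2) there is a solution with $h(UF)\le T^C$. We may write
\[
  UF=A-Y^{qt_1}B,
\]
where $A$ and~$B$ are homogeneous of degree~$t$ in~$z$, of degree less
than~$t_1$ in~$Y$, and of degree less than $(q+1)t_2$ in~$Y'$. Since
$\deg_Y(UF)\ge t_1$, we have $B\ne0$. Since $\deg_YB<\deg_YF$, we have
$F\nmid B$. Scale $U$ so that one coefficient of~$B$ is~$1$. Then
$\beta=B(\xi,\psi,\psi')/x_0^t$ is a nonzero function of size at most~$T^C$,
regular on~$\Omega$.

If $\beta(Q)\ne0$, then $\psi(Q)^{qt_1}$ is the value of $A/B$ at
$(\xi,\psi,\psi')(Q)$. So (H1) gives
\[
  qt_1h\bigl(\psi(Q)\bigr)\le t\,h(Q)+t_1h\bigl(\psi(Q)\bigr)
  +(q+1)t_2h\bigl(\psi'(Q)\bigr)+T^C .
\]
Multiply by~$\kappa$, and use \eqref{eq:tridegree} and $\kappa\le d\le CT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canht}]
If the orbit of~$P$ is not dense, then Theorem~\ref{thm:KSC}(b) gives~(a) with
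$\hhat_f(P)=0$ and any $\eta>\lambda_2$. So let the orbit be dense. Write
$P_n=f^n(P)$, $h_n=\hplus(P_n)$ and $\gamma=\lambda_2/\delta$, so that
$\delta^{-1}\le\gamma<1$. By Theorem~\ref{thm:KSC}(a), the orbit is generic and
\begin{equation}\label{eq:rough}
  h_n=\delta^ne^{o(n)}.
\end{equation}
We shall find an integer $\Lambda\ge2$, independent of~$P$, such that
\begin{equation}\label{eq:ratio}
  \Bigl|\frac{h_{n+1}}{h_n}-\frac{d_{m+1}}{d_m}\Bigr|\le\gamma^{m/2}
  \qquad\text{for $m$ large and $\Lambda m\le n\le2\Lambda m$.}
\end{equation}

Let $m,n$ be in this range, and put $Q=P_{n-m}$. By genericity, $x_0(Q)\ne0$.
Lemma~\ref{lem:pencil} provides quotients $\varphi,\varphi'$ of linear forms
with roots of unity as coefficients, regular at $P_n$ and~$P_{n+1}$
respectively, such that $\psi=\varphi\circ f^m$ and
$\psi'=\varphi'\circ f^{m+1}$ satisfy
\begin{equation}\label{eq:values}
  h\bigl(\psi(Q)\bigr)=h_n+O_P\bigl(\sqrt{h_n}\bigr),\qquad
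  h\bigl(\psi'(Q)\bigr)=h_{n+1}+O_P\bigl(\sqrt{h_n}\bigr).
\end{equation}
The lemma allows the linear forms to be general. So we may assume that the two
hyperplanes defining~$\varphi$ pull back to divisors on the graph of~$f^m$ that
meet in dimension at most $N-2$. Then $H_m-\Psi$ is represented by a divisor
whose image in~$X$ has dimension at most $N-2$, so $H_0^{N-1}\cdot\Psi=d_m$.
In the same way we arrange that $H_0^{N-1}\cdot\Psi'=d_{m+1}$.

Next choose the center $c\ne\pi(Q)$ so that $\psi$ and~$\psi'$ are regular on
the finite set $\pi^{-1}(c)$. The class $H_0-\Xi$ is represented by a divisor
lying over this set, and $\psi,\psi'$ are constant on its components. Together
with~\eqref{eq:onestep}, this gives
\[
  \Xi^{N-1}\cdot\Psi=d_m,\qquad\Xi^{N-1}\cdot\Psi'=d_{m+1},\qquad
  \Xi^{N-2}\cdot\Psi\cdot\Psi'\le C\deg_2(f^m).
\]
Apply Lemma~\ref{lem:compare} to $(\psi,\psi')$ and to $(\psi',\psi)$, with
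$T=C^m$ and $q=\lceil\delta^m\rceil$. We obtain two functions $\beta,\beta'$ of
size at most~$C_2^m$, regular at~$Q$, where $C_2$ is independent of $P$, $m$,
$n$ and~$\Lambda$. If neither vanishes at~$Q$, then the two inequalities give,
after increasing~$C_2$,
\begin{multline}\label{eq:two}
  q\,\bigl|d_{m+1}h(\psi(Q))-d_mh(\psi'(Q))\bigr|\\
  \le d_{m+1}h(\psi(Q))+d_mh(\psi'(Q))+Cq^2\deg_2(f^m)h_{n-m}+C_2^m .
\end{multline}

We now choose~$\Lambda$ so that neither can vanish. Fix an integer $J\ge1$ with
$C_2\gamma^J<1$, and require $\Lambda>J+1$. If $\beta(Q)=0$ or $\be'(Q)=0$,
then Proposition~\ref{prop:return}, applied to $P_{n-m-Jm}$ with $l=Jm$, gives
\[
  h_{n-m}\le C\,C_2^m\deg_2(f^{Jm})\,h_{n-m-Jm}+C_3^m,
\]
where $C_3\ge C_2$ is independent of $P$, $m$, $n$ and~$\Lambda$. Fix~$\Lambda$
so large that $C_3<\delta^{\Lambda-1}$. Since $n\asymp m$, it follows
from~\eqref{eq:rough} that the first term on the right is
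$(C_2\gamma^J)^me^{o(m)}h_{n-m}$, and that the second is $o(h_{n-m})$. This is
impossible for large~$m$. So \eqref{eq:two} holds.

Divide \eqref{eq:two} by $qd_mh_n$, and use \eqref{eq:onestep},
\eqref{eq:values} and $h_{n+1}\le Ch_n$. The result is
\[
  \Bigl|\frac{h_{n+1}}{h_n}-\frac{d_{m+1}}{d_m}\Bigr|
  \ll_P\frac1{\sqrt{h_n}}+\frac1q+\frac{q\deg_2(f^m)h_{n-m}}{d_mh_n}
  +\frac{C_2^m}{h_n}.
\]
By~\eqref{eq:rough}, the third term is $\gamma^me^{o(m)}$, and the others are
at most $\delta^{-m}e^{o(m)}$. This proves~\eqref{eq:ratio}.

Applying \eqref{eq:ratio} to both $m$ and $m+1$ with $n=\Lambda(m+1)$ shows
that $d_{m+1}/d_m$ converges with error $O(\gamma^{m/2})$. The limit is
$\delta$, because $d_m^{1/m}\to\delta$. In particular $d_m\asymp\delta^m$, as
is also known from~\cite{DF}. Taking $m=\lfloor n/\Lambda\rfloor$ now gives
\[
  \frac{h_{n+1}}{\delta h_n}=1+O_P(\rho^n),\qquad\rho=\gamma^{1/2\Lambda}<1 .
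\]
The product of these positive numbers therefore converges to a nonzero limit.
So $h_n=\hhat_f(P)\delta^n+O_P((\rho\delta)^n)$ with $\hhat_f(P)>0$. This
proves (a) and~(c), with $\eta=\rho\delta>\lambda_2$. The functional equation
in~(b) follows from~(a). If $\hhat_f$ is not identically zero, then we have
just seen that $d_n\asymp\delta^n$, so the upper bound in~(b) follows from
Theorem~\ref{thm:main}(a).
\end{proof}

\end{document}
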